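\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\iL}{\sqrt{-1}\Lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\newtheorem{question}[thm]{Question}

\begin{document}
\title{Deformation of harmonic bundles to variations of Hodge structure\\ over complete K\"ahler manifolds}
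\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an arbitrary complete K\"ahler manifold and let $(E,\theta,h)$ be a harmonic bundle on $X$. Suppose that its energy is finite, or that $X$ has finite volume and the curvature of $h$ is square integrable. We show that $(E,t\theta)$ has a canonical harmonic metric for every $t\in\C^*$, and that along a sequence $t\to0$ these harmonic bundles converge to a polarized complex variation of Hodge structure. In particular, every semisimple local system of finite energy on $X$ deforms to a variation of Hodge structure. This extends theorems of Simpson for compact manifolds and of Mochizuki for quasi-projective manifolds. The proof uses no compactification and no stability condition. It rests on a canonical $\C^*$-action on Hermitian--Yang--Mills Higgs bundles, which we construct over every non-compact K\"ahler manifold.
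\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a connected K\"ahler manifold of dimension $m$, and let $(E,\delbar_E,\theta)$ be a Higgs bundle of rank $n$ on it. For a Hermitian metric $h$ of $E$ with Chern connection $\nabla_h$, we write $F(\theta,h)$ for the curvature of $\nabla_h+\theta+\theta^{*h}$. We call $h$ \emph{harmonic} if $F(\theta,h)=0$, and \emph{Hermitian--Yang--Mills} (HYM) if $\Lambda F(\theta,h)=0$. The two notions agree when $m=1$. When $m\geq 2$, harmonicity is an overdetermined system.

Suppose first that $X$ is compact. By the work of Hitchin \cite{Hit} and Simpson \cite{S88}, a harmonic metric exists exactly when the Higgs bundle is polystable with vanishing Chern numbers. These conditions are unchanged when $\theta$ is replaced by $t\theta$, so $\C^*$ acts on harmonic bundles. Simpson \cite{S92} showed that as $t\to0$ every orbit tends to a polarized complex variation of Hodge structure. Thus every local system on $X$ deforms to such a variation. This is one of the main sources of restrictions on the fundamental group of $X$.

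On a non-compact manifold there is in general no algebraic criterion for the existence of harmonic metrics, and this argument is not available. In their study of the Hitchin section over open surfaces, Li and Mochizuki \cite[\S1.4]{LM} asked whether rescaling the Higgs field at least preserves the existence of a harmonic metric when $m=1$. We study the question behind theirs, in all dimensions.

\begin{question}\label{Q}
Let $(E,\theta,h)$ be a harmonic bundle on a non-compact K\"ahler manifold.\\
(1) Does $h$ determine a harmonic metric of $(E,t\theta)$, in such a way that $\C^*$ acts?\\
(2) If so, does the orbit approach a variation of Hodge structure as $t\to0$?
\end{question}

\begin{rem}
1. For $|t|=1$ the metric $h$ itself works. This circle action is enough to show that rigid local systems of finite energy are variations of Hodge structure. It does not change the energy, and it gives no information on (2).\\
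2. For tame harmonic bundles on quasi-projective manifolds, both parts follow from Mochizuki's Kobayashi--Hitchin correspondence for parabolic Higgs bundles \cite{M06}. He deduced that every local system on such a manifold deforms to a variation of Hodge structure. The correspondence was extended to the wild case in \cite{M11}. Jiang and Li \cite{JL} have recently treated regular parabolic Higgs sheaves on compact K\"ahler manifolds. These works use a compactification by a divisor.\\
3. Without a compactification, HYM metrics have been constructed under analytic stability together with assumptions on the geometry of $X$ at infinity. See \cite{S88,M20,ZZZ,WZ}.\\
4. On a compact Riemann surface and in rank two, Hu \cite[Proposition 1.2]{Hu} bounded the derivative of the harmonic metric with respect to $\log t$ by a maximum principle for its larger eigenvalue. This is the closest earlier result to the estimate in \S\ref{sec:comparison}.
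\end{rem}

From now on $X$ is non-compact.

\subsection{Deformation to variations of Hodge structure}

We consider harmonic bundles satisfying the following.

\begin{condition}\label{cond}
The manifold $X$ is complete, and one of the following holds.
\begin{itemize}
\item[(A)] The energy $\int_X|\theta|_h^2$ is finite.
\item[(B)] The volume of $X$ is finite, and $\int_X|F(\nabla_h)|_h^2$ is finite.
\end{itemize}
\end{condition}

Nothing is assumed about the curvature, the ends or the topological type of $X$. Our main result answers Question \ref{Q} in this setting.

\begin{thm}[Theorems \ref{thm:action}, \ref{thm:flat} and \ref{thm:limit}]\label{thm:main}
Let $(E,\theta,h)$ be a harmonic bundle satisfying Condition \ref{cond}.
\begin{itemize}
\item[(i)] For every $t\in\C^*$ there is a canonical harmonic metric $h_t$ of $(E,t\theta)$. It is mutually bounded with $h$ and depends continuously on $t$.
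\item[(ii)] There is a sequence $t_i\to0$ such that $(E,t_i\theta,h_{t_i})$ converges to a polarized complex variation of Hodge structure.
\end{itemize}
In case (A), the energy of $(E,t\theta,h_t)$ is finite and non-decreasing in $|t|$.
\end{thm}

We say that a representation $\rho:\pi_1(X)\to GL(n,\C)$ has \emph{finite energy} if there is a $\rho$-equivariant map $\widetilde X\to GL(n,\C)/U(n)$ whose energy density is integrable on $X$.

\begin{cor}[Corollary \ref{cor:rep}]
Let $X$ be a complete K\"ahler manifold with finitely generated fundamental group. Every semisimple representation of finite energy lies in the same connected component of $\Hom(\pi_1(X),GL(n,\C))$ as the monodromy of a polarized complex variation of Hodge structure.
\end{cor}

This gives restrictions on $\pi_1(X)$ of the kind Simpson found in the compact case (Corollary \ref{cor:SL}). Case (B) covers all tame and good wild harmonic bundles on the complement of a normal crossing divisor in a compact K\"ahler manifold, projective or not (Corollary \ref{cor:wild}).

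\subsection{The action on Hermitian--Yang--Mills metrics}

The metric $h_t$ is constructed first as a HYM metric. This step needs no hypothesis, not even completeness.

\begin{thm}[Theorem \ref{thm:action}]
Let $h$ be a HYM metric of $(E,\theta)$ on a non-compact K\"ahler manifold. The solutions of the Dirichlet problems for $(E,t\theta)$ with boundary value $h$ converge, along any exhaustion, to one and the same HYM metric $h_t$. We have $(h_a)_b=h_{ab}$. The eigenvalues of $\log(h^{-1}h_t)$ are at most $(n-1)\bigl|\log|t|\bigr|$ in absolute value.
\end{thm}

For $m=1$ this answers the question of Li and Mochizuki. What matters here are the group law and the uniform bound, because they allow us to follow an orbit all the way to $t=0$.

The domination theorems of \cite{Li,LM} compare the determinants of two metrics on a fixed holomorphic flag. We compare them on the flag of eigenspaces of their ratio. Harmonicity of $h_t$ then follows from Simpson's Chern--Weil argument with a cut-off function. The limit is found from a pointwise version of Hitchin's monotonicity of the energy.

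\subsection{Further questions}

1. We obtain the limit only along a sequence. We do not know whether the whole orbit converges as $t\to 0$, as it does in the compact case.

2. For $m\geq2$ we do not know whether $h_t$ is harmonic when Condition \ref{cond} fails.

3. For $m=1$, part (ii) of Theorem \ref{thm:main} holds for every harmonic bundle if $X$ has no Green function (Theorem \ref{thm:limit}). The case of infinite energy on the unit disk is left open.

\subsection*{Organization}
In \S\ref{sec:prelim} we collect known results and two formulas. In \S\ref{sec:comparison} we compare HYM metrics of proportional Higgs fields, and in \S\ref{sec:action} we construct the action. Harmonicity is proved in \S\ref{sec:flat}, and the limit is studied in \S\ref{sec:limit}. The applications are in \S\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

We put $\Delta=\iL\del\delbar$ and $K(\theta,h)=\iL F(\theta,h)$. Thus
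\[
K(\theta,h)=\iL\bigl(F(\nabla_h)+[\theta,\theta^{*h}]\bigr).
\]
Norms of forms are normalized by $\iL(\alpha\wedge\overline\alpha)=|\alpha|^2$ for $(1,0)$-forms $\alpha$. A \emph{domain} is a relatively compact connected open subset of $X$ with smooth boundary. An \emph{exhaustion} is an increasing sequence of domains whose union is $X$.

\subsection{Dirichlet problem and convergence}

\begin{prop}\label{prop:dirichlet}
Let $Y$ be a domain and $h$ a Hermitian metric of $E$. There is a unique HYM metric of $(E,\theta)|_Y$ which is smooth up to the boundary and equals $h$ on $\del Y$.
\end{prop}

This is Donaldson's theorem \cite{Don} when $\theta=0$. His proof applies to Simpson's heat flow \cite[\S6]{S88}; see \cite[\S5]{ZZZ} for Higgs bundles.

\begin{prop}\label{prop:compact}
Let $\{Y_i\}$ be an exhaustion, let $c_i\to c$ be positive numbers, and let $k_i$ be a HYM metric of $(E,c_i\theta)|_{Y_i}$. Suppose that $k_i$ and $k_i^{-1}$ are locally bounded, uniformly in $i$. Then a subsequence converges in $C^\infty_{\rm loc}$ to a HYM metric of $(E,c\theta)$.
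\end{prop}
\pf
By the equation, $\Lambda F(\nabla_{k_i})$ is locally uniformly bounded. The interior estimate of Bando and Siu (\cite[Proposition 1]{BS}, \cite[Appendix C]{JW}) then bounds $k_i$ locally in $C^{1,\alpha}$. Higher derivatives are bounded by elliptic regularity.
\qed

\subsection{Two formulas}

Given metrics $h$ and $k$, define $s$ by $k(v,w)=h(sv,w)$. We write $k=hs$ and $u=u(h,k)=\log s$. Let $u_1\geq\dots\geq u_n$ be the eigenvalues of $u$, and let $\|u\|=\max|u_p|$. At a given point we choose an $h$-orthonormal eigenbasis $e_1,\dots,e_n$. The entries of an endomorphism $A$ are defined by $Ae_q=\sum_pA_{pq}e_p$. Thus
\[
|\theta|_h^2=\sum_{p,q}|\theta_{pq}|^2,\qquad |\theta|_k^2=\sum_{p,q}e^{u_p-u_q}|\theta_{pq}|^2 .
\]
If $A$ is diagonal in this basis, with eigenvalues $a_p$, then
\begin{equation}\label{eq:moment}
\tr\bigl(A\,\iL[\theta,\theta^{*k}]\bigr)=\sum_{p,q}(a_p-a_q)\,e^{u_p-u_q}|\theta_{pq}|^2 .
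\end{equation}
The same formula without the exponential factor holds for $h$.

Put $D''=\delbar_E+\theta$ and $D'_h=\del_h+\theta^{*h}$. They act as derivations on $\End(E)$-valued forms, and $(D'')^2=0$. By \cite[Lemma 3.1]{S88},
\begin{equation}\label{eq:change}
F(\theta,k)=F(\theta,h)+D''(s^{-1}D'_hs).
\end{equation}
If $h$ and $k$ are both HYM for $\theta$, it follows that
\begin{equation}\label{eq:trace}
\Lambda D''D'_hs=\Lambda\bigl(D''s\cdot s^{-1}D'_hs\bigr),\qquad \Delta\tr s=|D''s\cdot s^{-1/2}|_h^2 .
\end{equation}

Let $\psi(y)=(1-e^{-y})/y$, with $\psi(0)=1$. This function is positive. We set
\[
I(u)=\sum_{p,q}\psi(u_p-u_q)\,|(\del_hu)_{pq}|^2 .
\]

\begin{lem}\label{lem:identity}
Let $t>0$. If $h$ is HYM for $\theta$ and $k$ is HYM for $t\theta$, then
\begin{equation}\label{eq:identity}
\tfrac12\Delta|u|^2=I(u)+\sum_{p,q}(u_p-u_q)\bigl(t^2e^{u_p-u_q}-1\bigr)|\theta_{pq}|^2 .
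\end{equation}
\end{lem}
\pf
The form $\gamma=s^{-1}\del_hs$ has entries $\psi(u_p-u_q)(\del_hu)_{pq}$. Hence $\tr(u\gamma)=\frac12\del|u|^2$ and $\iL\tr(\gamma\wedge\delbar u)=I(u)$. We apply $\iL\delbar$ to the first equality and use $\delbar\gamma=F(\nabla_k)-F(\nabla_h)$. This gives
\[
\tfrac12\Delta|u|^2=I(u)-\tr\bigl(u\,\iL(F(\nabla_k)-F(\nabla_h))\bigr).
\]
Now substitute the two HYM equations and use (\ref{eq:moment}).
\qed

\subsection{Harmonic majorants}\label{ss:majorant}

For a continuous function $f$ and a domain $Y$, let $P_Yf$ be the harmonic function on $Y$ with boundary value $f$. If $f$ is bounded and subharmonic on $X$, then $P_Yf$ increases with $Y$. Its limit $\widehat f$ is the least harmonic majorant of $f$. The function $\widehat f-f$ is bounded and non-negative, and $P_Y(\widehat f-f)\to0$ as $Y$ exhausts $X$.

We also use the following standard fact. Suppose that $f$ is continuous, and that near every point $x$ there is a smooth function $\varphi\leq f$ with $\varphi(x)=f(x)$ and $\Delta\varphi(x)\geq0$. Then $f$ is subharmonic.

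\section{Comparison of metrics for proportional Higgs fields}\label{sec:comparison}

For metrics $h,k$ and a number $\tau\geq0$, we define continuous functions
\[
\sigma_j(h,k)=u_1+\dots+u_j,\qquad
\Phi_\tau(h,k)=\max_{0\leq j\leq n}\bigl(\sigma_j(h,k)-j(n-j)\tau\bigr).
\]
Here $\sigma_0=0$, so that $\Phi_\tau\geq0$.

\begin{lem}\label{lem:support}
Let $h,k$ be any metrics, and let $a,b>0$. Fix $x\in X$ and $1\leq j\leq n$. Let $\pi$ be the orthogonal projection of $E_x$ onto the span of $e_1,\dots,e_j$. There is a smooth function $\varphi\leq\sigma_j(h,k)$ near $x$, with equality at $x$, such that at $x$
\begin{align*}
\Delta\varphi\ \geq\ &\sum_{p\leq j<q}\Bigl((b^2e^{u_p-u_q}-a^2)|\theta_{pq}|^2+(a^2-b^2e^{u_q-u_p})|\theta_{qp}|^2\Bigr)\\
&+\tr\bigl(\pi K(a\theta,h)\bigr)-\tr\bigl(\pi K(b\theta,k)\bigr).
\end{align*}
\end{lem}
\pf
Choose a local holomorphic section $\xi$ of $\bigwedge^jE$ with $\xi(x)=e_1\wedge\dots\wedge e_j$ and $(\nabla_h\xi)(x)=0$. Put $\varphi=\log|\xi|_k^2-\log|\xi|_h^2$. The largest eigenvalue of $\bigwedge^js$ is $e^{\sigma_j}$. Hence $\varphi\leq\sigma_j$, with equality at $x$.

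The projection $\pi$ is orthogonal for both metrics. The curvature formula for the norm of a holomorphic section gives, at $x$,
\[
\Delta\log|\xi|_k^2\geq-\tr\bigl(\pi\,\iL F(\nabla_k)\bigr),\qquad
\Delta\log|\xi|_h^2=-\tr\bigl(\pi\,\iL F(\nabla_h)\bigr).
\]
The second relation is an equality because $\nabla_h\xi$ vanishes at $x$. We express the curvatures through $K(b\theta,k)$ and $K(a\theta,h)$, and apply (\ref{eq:moment}) with $A=\pi$.
\qed

\begin{prop}\label{prop:subharmonic}
Let $h$ be HYM for $a\theta$ and let $k$ be HYM for $b\theta$. If $\tau\geq|\log(b/a)|$, then $\Phi_\tau(h,k)$ is subharmonic.
\end{prop}
\pf
Fix $x$, and let $j$ attain the maximum in the definition of $\Phi_\tau$ at $x$. We need a smooth function which touches $\Phi_\tau$ from below at $x$ and has non-negative Laplacian there. If $j=0$ we take the function $0$. If $j=n$ we take the function of Lemma \ref{lem:support}, where the sum is empty.

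Suppose $0<j<n$. Comparing the index $j$ with $j-1$ and with $j+1$, we find at $x$
\[
u_j\geq(n-2j+1)\tau,\qquad u_{j+1}\leq(n-2j-1)\tau .
\]
Hence $u_p-u_q\geq2\tau\geq2|\log(b/a)|$ whenever $p\leq j<q$. Every term of the sum in Lemma \ref{lem:support} is therefore non-negative, and we take $\varphi-j(n-j)\tau$.
\qed

\begin{cor}\label{cor:bound}
Let $h$ and $k$ be HYM metrics on a domain $Y$ for $a\theta$ and $b\theta$ respectively, and suppose that they agree on $\del Y$. Then $\det k=\det h$ and
\[
\sigma_j(h,k)\leq j(n-j)\,|\log(b/a)|\qquad(1\leq j\leq n-1).
\]
In particular $\|u(h,k)\|\leq(n-1)|\log(b/a)|$.
\end{cor}
\pf
Let $\tau=|\log(b/a)|$. The functions $\Phi_\tau(h,k)$ and $\Phi_\tau(k,h)$ are subharmonic, non-negative, and zero on $\del Y$. So they vanish identically.
\qed

We also need a comparison with a metric which is not HYM.

\begin{lem}\label{lem:approx}
Let $g_0$ be a metric and $w$ a smooth function on $X$ such that $|K(\theta,g_0)|_{g_0}\leq\Delta w$. Let $g$ be the HYM metric of $(E,\theta)|_Y$ with boundary value $g_0$. Then $\|u(g_0,g)\|\leq P_Yw-w$ on $Y$.
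\end{lem}
\pf
Use Lemma \ref{lem:support} with $j=1$ and $a=b=1$. The sum is non-negative, so $\sigma_1(g_0,g)+w$ and $\sigma_1(g,g_0)+w$ are subharmonic. Both equal $w$ on $\del Y$.
\qed

\section{The $\C^*$-action}\label{sec:action}

\subsection{Statement}

In this section $X$ is any non-compact K\"ahler manifold, and $h$ is a HYM metric of $(E,\theta)$. For $t\in\C^*$ and a domain $Y$, let $h_t^Y$ be the HYM metric of $(E,t\theta)|_Y$ with boundary value $h$. The equation involves only $|t|$, so $h^Y_t=h^Y_{|t|}$.

\begin{thm}\label{thm:action}
\begin{itemize}
\item[(i)] Along any exhaustion, $h^Y_t$ converges in $C^\infty_{\rm loc}$ to a HYM metric $h_t$ of $(E,t\theta)$. The limit does not depend on the exhaustion.
\item[(ii)] We have $\det h_t=\det h$ and $\sigma_j(h,h_t)\leq j(n-j)\bigl|\log|t|\bigr|$. In particular $\|u(h,h_t)\|\leq(n-1)\bigl|\log|t|\bigr|$.
\item[(iii)] We have $h_1=h$ and $(h_a)_b=h_{ab}$. The map $t\mapsto h_t$ is continuous in $C^\infty_{\rm loc}$.
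\item[(iv)] The construction commutes with isomorphisms, direct sums, tensor products and duals.
\end{itemize}
\end{thm}

By Corollary \ref{cor:bound} and Proposition \ref{prop:compact}, every exhaustion has a subsequence along which $h^Y_t$ converges. The difficulty is to identify the limit. Mutual boundedness with $h$ does not determine it, even for a line bundle on the disk.

\subsection{An order relation at infinity}

Fix $T>0$. Let $\cH$ be the set of metrics which are mutually bounded with $h$ and are HYM for $c\theta$ for some $c\in[e^{-T},e^T]$. Put $\Phi=\Phi_{2T}$. For $k,g\in\cH$, the function $\Phi(k,g)$ is bounded, and it is subharmonic by Proposition \ref{prop:subharmonic}.

\begin{df}
For $k,k'\in\cH$, we write $k\preceq k'$ if $\widehat{\Phi(k,g)}\leq\widehat{\Phi(k',g)}$ for every $g\in\cH$.
\end{df}

This relation is transitive.

\begin{lem}\label{lem:order}
Let $k'\in\cH$ and $c\in[e^{-T},e^T]$. Let $k^Y$ be the HYM metric of $(E,c\theta)|_Y$ with boundary value $k'$, and let $k$ be the limit of $k^Y$ along some exhaustion. Then $k\in\cH$, $\det k=\det k'$ and $k\preceq k'$.
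\end{lem}
\pf
The first two claims follow from Corollary \ref{cor:bound}. For $g\in\cH$, the function $\Phi(k^Y,g)$ is subharmonic on $Y$ and equals $\Phi(k',g)$ on $\del Y$. Hence
\[
\Phi(k^Y,g)\leq P_Y\Phi(k',g)\leq\widehat{\Phi(k',g)} .
\]
In the limit, $\widehat{\Phi(k',g)}$ is a harmonic majorant of $\Phi(k,g)$.
\qed

\begin{prop}\label{prop:rigid}
Let $k,k'\in\cH$ be HYM for the same Higgs field $c\theta$, with $\det k=\det k'$. If $k\preceq k'$, then $k=k'$.
\end{prop}
\pf
Write $k'=ks$. We shall test the relation against a HYM metric lying far out on the geodesic from $k$ through $k'$. Fix an integer $r\geq1$ and put
\[
g_0=k's^r=ks^{r+1}.
\]

\emph{Step 1: the metric $g_0$ is close to a HYM metric.} Let $D''$ and $D'=D'_k$ be the operators of $(E,c\theta)$. By (\ref{eq:change}),
\[
K(c\theta,g_0)=\iL D''\bigl(s^{-r-1}D'(s^{r+1})\bigr).
\]
Expand this by the Leibniz rule. Apart from powers of $s$, each term contains either one factor $D''D's$, or one factor $D''s$ and one factor $D's$. By the first formula in (\ref{eq:trace}), the terms of the first kind reduce to terms of the second kind. We have $|D's|=|D''s|$ because $s$ is self-adjoint, and $s^{\pm1}$ are bounded. The second formula in (\ref{eq:trace}) therefore gives a constant $C_r$ with
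\[
|K(c\theta,g_0)|_{g_0}\leq C_r\,\Delta\tr s .
\]
The function $w=C_r\tr s$ is bounded and subharmonic. Put $\eta=\widehat w-w$. We solve the Dirichlet problems for $c\theta$ with boundary value $g_0$. By Lemma \ref{lem:approx} and Proposition \ref{prop:compact}, a subsequence converges to a HYM metric $g$ with $\|u(g_0,g)\|\leq\eta$. As $\eta$ is bounded, $g\in\cH$. From $e^{-\eta}g_0\leq g\leq e^\eta g_0$ we obtain
\begin{equation}\label{eq:close}
|\Phi(k,g)-\Phi(k,g_0)|\leq n\eta,\qquad|\Phi(k',g)-\Phi(k',g_0)|\leq n\eta .
\end{equation}

\emph{Step 2: the test.} Write $\sigma_j=\sigma_j(k,k')$ and $\delta=\max_j\sigma_j=\Phi_0(k,k')$. The function $\delta$ is bounded, non-negative and subharmonic. Put $c_j=2Tj(n-j)$ and $M=\max_jc_j$. Then
\[
\Phi(k',g_0)=\max_j(r\sigma_j-c_j),\qquad \Phi(k,g_0)=\max_j\bigl((r+1)\sigma_j-c_j\bigr).
\]
If $j$ attains the first maximum at some point, then $r\sigma_j\geq r\delta-M$ there. Using this $j$ in the second maximum, we get $\Phi(k,g_0)\geq\Phi(k',g_0)+\delta-M/r$. By (\ref{eq:close}),
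\[
\Phi(k,g)+2n\eta\geq\Phi(k',g)+\delta-M/r .
\]
Apply $P_Y$ and let $Y$ exhaust $X$. Since $P_Y\eta\to0$, we find
\[
\widehat{\Phi(k,g)}\geq\widehat{\Phi(k',g)}+\widehat\delta-M/r .
\]
Now $k\preceq k'$ gives $\delta\leq\widehat\delta\leq M/r$. The constant $M$ does not depend on $r$, so $\delta=0$. All eigenvalues of $s$ are thus at most $1$, and their product is $1$. Hence $s$ is the identity.
\qed

\subsection{Proof of Theorem \ref{thm:action}}

We may assume $t>0$, and we take $T\geq|\log t|$. Let $k_1$ and $k_2$ be limits of $h_t^Y$ along two exhaustions. Let $h'$ be a limit of the HYM metrics for $\theta$ with boundary value $k_1$. Lemma \ref{lem:order} gives $h'\preceq k_1\preceq h$, so $h'=h$ by Proposition \ref{prop:rigid}. Therefore $h\preceq k_1$. It follows that $k_2\preceq h\preceq k_1$, and Proposition \ref{prop:rigid} gives $k_1=k_2$. All convergent subsequences have the same limit, which proves (i). We have also shown that
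\[
h_t\preceq h\preceq h_t .
\]

Part (ii) follows from Corollary \ref{cor:bound}. For (iii), let $a,b>0$ and take $T\geq|\log a|+|\log b|$. Then $(h_a)_b\preceq h_a\preceq h\preceq h_{ab}$, so $(h_a)_b=h_{ab}$ by Proposition \ref{prop:rigid}. Applying (ii) to $h_a$, we see that $t\mapsto h_t$ is continuous in the uniform topology. By Proposition \ref{prop:compact} it is continuous in $C^\infty_{\rm loc}$. Part (iv) holds on each domain by the uniqueness in Proposition \ref{prop:dirichlet}, and it passes to the limit.
\qed

\begin{rem}
By (iv), compatibility with a non-degenerate symmetric pairing of $(E,\theta)$, in the sense of \cite{LM}, is preserved along the orbit.

The bound in (ii) is sharp. On the thrice-punctured sphere, take the Higgs bundle $(\mathbb K_{X,n},\theta(\mathbf 0))$ of \cite{LM} with its metric $h_X$. For $t>0$, the metric $h_X\cdot\operatorname{diag}(t^{n-1},t^{n-3},\dots,t^{1-n})$ is harmonic for $t\theta(\mathbf 0)$. Bounded subharmonic functions on this surface are constant. By (\ref{eq:trace}), the ratio of this metric and $(h_X)_t$ is self-adjoint and commutes with the regular nilpotent field $\theta(\mathbf 0)$. So it is a scalar, and the two metrics coincide.
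\end{rem}

\section{Harmonicity of the deformed metrics}\label{sec:flat}

Let $(E,\theta,h)$ be a harmonic bundle. Separating the equation $F(\theta,h)=0$ into types, we have
\begin{equation}\label{eq:harm}
F(\nabla_h)=-[\theta,\theta^{*h}],\qquad\del_h\theta=0,\qquad\delbar\theta^{*h}=0 .
\end{equation}
Fix $t>0$ and write $h_t=hs$. In this section $D''=\delbar_E+t\theta$ and $D'=\del_h+t\theta^{*h}$, and we put $\alpha=s^{-1}D's$. The metrics $h$ and $h_t$ are mutually bounded, so either can be used to define $L^p$-spaces.

\begin{lem}\label{lem:L2}
If $F(\nabla_h)\in L^1$, then $\alpha\in L^2$.
\end{lem}
\pf
Let $u=u(h,h_t^Y)$ and $y_{pq}=u_p-u_q$. The function $|u|^2$ vanishes to second order on $\del Y$, so $\int_Y\Delta|u|^2=0$. We integrate (\ref{eq:identity}) and use (\ref{eq:moment}):
\[
\int_Y\Bigl(I(u)+t^2\sum_{p,q}y_{pq}(e^{y_{pq}}-1)|\theta_{pq}|^2\Bigr)
=(1-t^2)\int_Y\tr\bigl(u\,\iL[\theta,\theta^{*h}]\bigr).
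\]
By Corollary \ref{cor:bound}, $u$ is bounded independently of $Y$.By (\ref{eq:harm}), the right side is therefore at most a constant times $\|F(\nabla_h)\|_{L^1}$. The integrand on the left is at least a positive constant times $|\del_hu|^2+|[\theta,u]|^2$. This in turn is at least a positive constant times $|e^{-u}D'e^u|^2$. All these constants are independent of $Y$, and Fatou's lemma finishes the proof.
\qed

\begin{thm}\label{thm:flat}
Under Condition \ref{cond}, the metric $h_t$ is harmonic.
\end{thm}
\pf
We may assume $m\geq2$. In both cases of the condition, $F(\nabla_h)\in L^1$. In case (A) this follows from (\ref{eq:harm}), and in case (B) from the Cauchy--Schwarz inequality. Hence $\alpha\in L^2$.

Put $F=F(t\theta,h_t)$ and $F_0=F(t\theta,h)$. By (\ref{eq:harm}) and (\ref{eq:change}),
\[
F_0=(t^2-1)[\theta,\theta^{*h}]=D''\bigl((t-t^{-1})\theta^{*h}\bigr),\qquad F=F_0+D''\alpha .
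\]
In particular $D''F_0=D''F=0$. Because $\Lambda F=0$, the Riemann bilinear relations give
\[
\tr(F\wedge F)\wedge\omega^{m-2}=c_m|F|^2_{h_t}\,\omega^m
\]
with $c_m>0$; see \cite[Proposition 3.4]{S88}.

By completeness, there is a compactly supported Lipschitz function $\chi_R$ with $0\leq\chi_R\leq1$ and $|d\chi_R|\leq1/R$ which equals $1$ on the ball of radius $R$ about a base point. Below, $C$ denotes constants independent of $R$.

\emph{Case (A).} We have $F=D''\beta$, where $\beta=\alpha+(t-t^{-1})\theta^{*h}$ is in $L^2$. The trace of a graded commutator vanishes, so $\tr(F\wedge F)=\delbar\tr(\beta\wedge F)$. Multiplying by $\chi_R^2\omega^{m-2}$ and using Stokes' theorem, we get
\[
\|\chi_RF\|_{L^2}^2\leq CR^{-1}\|\beta\|_{L^2}\|\chi_RF\|_{L^2}.
\]
Letting $R\to\infty$ gives $F=0$.

\emph{Case (B).} Now $F_0\in L^2$. Since $\theta\wedge\theta=0$ and $\theta^{*h}\wedge\theta^{*h}=0$,
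\[
\tr\bigl([\theta,\theta^{*h}]\wedge[\theta,\theta^{*h}]\bigr)
=\tr(\theta\theta^{*h}\theta\theta^{*h})+\tr(\theta^{*h}\theta\theta^{*h}\theta)=0 .
\]
The last equality holds because a cyclic permutation of four $1$-forms changes the sign. Hence
\[
\tr(F\wedge F)=\tr\bigl((F-F_0)\wedge(F+F_0)\bigr)=\delbar\tr\bigl(\alpha\wedge(F+F_0)\bigr).
\]
As before we obtain
\[
\|\chi_RF\|_{L^2}^2\leq CR^{-1}\|\alpha\|_{L^2}\bigl(\|\chi_RF\|_{L^2}+\|F_0\|_{L^2}\bigr).
\]
Letting $R\to\infty$ again gives $F=0$.
\qed

\section{The limit as $t\to0$}\label{sec:limit}

\subsection{Statement}

Fix a base point of the universal cover $\widetilde X$. Given a harmonic bundle, choose an orthonormal basis of the fibre at this point and extend it to a flat frame on $\widetilde X$. We obtain a monodromy representation $\rho$ and a $\rho$-equivariant pluriharmonic map $f:\widetilde X\to GL(n,\C)/U(n)$, which is the matrix of the metric. In this frame the Higgs field is $-\frac12f^{-1}\del f$ and the Chern connection is $d+\frac12f^{-1}df$.

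A sequence of harmonic bundles \emph{converges} if, for suitable choices of these bases, the maps converge in $C^\infty_{\rm loc}$ and the representations converge pointwise.

Recall that $X$ has no Green function if and only if there are compactly supported Lipschitz functions $\chi_i$, equal to $1$ on the members of an exhaustion, with $\int_X|d\chi_i|^2\to0$. This holds when $X$ is complete and has finite volume, since we may take the functions $\chi_R$ above.

\begin{thm}\label{thm:limit}
Let $(E,\theta,h)$ be a harmonic bundle such that $h_t$ is harmonic for all $t$. Suppose that its energy is finite, or that $X$ has no Green function. Then there is a sequence $t_i\to0$ such that $(E,t_i\theta,h_{t_i})$ converges to a polarized complex variation of Hodge structure. If the energy is finite, then $\int_X|t\theta|^2_{h_t}$ is non-decreasing in $|t|$.
\end{thm}

Theorem \ref{thm:main} follows from Theorems \ref{thm:action}, \ref{thm:flat} and \ref{thm:limit}.

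\subsection{Monotonicity of the energy}

Let $t>0$. Let $h$ be HYM for $\theta$ and let $k$ be HYM for $t\theta$. Put $x_{pq}=u_p-u_q+2\log t$ and
\[
\cD(h,k)=I(u)+\sum_{p,q}x_{pq}(e^{x_{pq}}-1)|\theta_{pq}|^2\ \geq\ 0 .
\]
We have $\sum(e^{x_{pq}}-1)|\theta_{pq}|^2=|t\theta|_k^2-|\theta|_h^2$. So (\ref{eq:identity}) can be written as
\begin{equation}\label{eq:defect}
\cD(h,k)=2\log t\,\bigl(|t\theta|_k^2-|\theta|_h^2\bigr)+\tfrac12\Delta|u|^2 .
\end{equation}

\begin{lem}\label{lem:monotone}
If $\int_X|\theta|_h^2<\infty$, then
\[
\int_X\cD(h,h_t)\leq2\log t\int_X\bigl(|t\theta|_{h_t}^2-|\theta|_h^2\bigr).
\]
\end{lem}
\pf
Integrate (\ref{eq:defect}) over $Y$ with $k=h_t^Y$. The last term contributes zero. Let $Y$ exhaust $X$. We use Fatou's lemma on the left. On the right we use dominated convergence, which applies by Corollary \ref{cor:bound}.
\qed

Together with the group law, this proves the last assertion of Theorem \ref{thm:limit}.

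We now follow the orbit in discrete steps. For integers $j\geq0$, put
\[
\theta_j=e^{-j}\theta,\qquad k_j=h_{e^{-j}},\qquad v_j=u(k_j,k_{j+1}),\qquad\varepsilon_j=|\theta_j|_{k_j}^2 .
\]
By Theorem \ref{thm:action}, $k_{j+1}=(k_j)_{1/e}$ and $\|v_j\|\leq n-1$. Let $\cD_j=\cD(k_j,k_{j+1})$, formed with the Higgs field $\theta_j$ and $t=1/e$. The entries of $[v_j,\theta_j]-2\theta_j$ are $x_{pq}(\theta_j)_{pq}$, and the numbers $x_{pq}$ are bounded in terms of $n$. Hence there is $c>0$, depending only on $n$, such that
\begin{equation}\label{eq:coercive}
\cD_j\geq c\,\Bigl(|\nabla_{k_j}v_j|_{k_j}^2+\bigl|[v_j,\theta_j]-2\theta_j\bigr|_{k_j}^2\Bigr).
\end{equation}

\begin{lem}\label{lem:small}
Under the assumptions of Theorem \ref{thm:limit}, there is a sequence $j(i)\to\infty$ such that $\cD_{j(i)}\to0$ in $L^1_{\rm loc}(X)$.
\end{lem}
\pf
If the energy is finite, Lemma \ref{lem:monotone} gives $\int_X\cD_j\leq2\int_X(\varepsilon_j-\varepsilon_{j+1})$. So $\sum_j\int_X\cD_j<\infty$.

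Suppose that $X$ has no Green function, and let $\chi$ be one of the functions $\chi_i$. Integrating by parts and using (\ref{eq:coercive}) and the bound on $v_j$, we have
\[
\Bigl|\int_X\chi^2\Delta|v_j|^2\Bigr|\leq\int_X\chi^2\cD_j+C\int_X|d\chi|^2 ,
\]
where $C$ depends only on $n$. Then (\ref{eq:defect}) yields
\[
\int_X\chi^2\cD_j\leq4\int_X\chi^2(\varepsilon_j-\varepsilon_{j+1})+C\int_X|d\chi|^2 .
\]
Sum over $0\leq j<2N$. The first terms on the right telescope, so some $j$ with $N\leq j<2N$ satisfies
\[
\int_X\chi^2\cD_j\leq\frac4N\int_X\chi^2\varepsilon_0+2C\int_X|d\chi|^2 .
\]
For $\chi=\chi_i$, choose $N\geq i$ so large that the first term on the right is at most $1/i$. This defines $j(i)$.
\qed

\subsection{Proof of Theorem \ref{thm:limit}}

We use Simpson's main estimate in the following local form \cite[Proposition 2.1]{M16}. For a harmonic bundle on a disk, the norm of the Higgs field on a smaller disk is bounded in terms of the rank, the radii, and a bound for the eigenvalues of the Higgs field.

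The restriction of $(E,\theta_j,k_j)$ to any coordinate disk in $X$ is a harmonic bundle. The eigenvalues of $\theta_j=e^{-j}\theta$ are locally bounded, uniformly in $j$. So the functions $\varepsilon_j$ are locally bounded, uniformly in $j$.

Let $(\rho_j,f_j)$ be the pair associated with $(E,\theta_j,k_j)$. The maps $f_j$ are harmonic. They take the same value at the base point, and their differentials are locally uniformly bounded. By elliptic regularity, a subsequence of $f_{j(i)}$ converges in $C^\infty_{\rm loc}$. By equivariance, $\rho_j(\gamma)$ is bounded for each $\gamma\in\pi_1(X)$. After a diagonal argument, the representations converge too. The limit is a harmonic bundle $(E_\infty,\theta_\infty,h_\infty)$, with Chern connection $\nabla_\infty$.

In the flat frames, the $v_j$ are equivariant matrix-valued functions on $\widetilde X$, and they are locally uniformly bounded. By Lemma \ref{lem:small} and (\ref{eq:coercive}), the functions $v_{j(i)}$ are bounded in $L^2_{1,\rm loc}$. By Rellich's theorem, a further subsequence converges in $L^2_{\rm loc}$. Its limit is a self-adjoint endomorphism $v$ of $E_\infty$ satisfying
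\[
\nabla_\infty v=0,\qquad[v,\theta_\infty]=2\theta_\infty .
\]
Thus $v$ is smooth and has constant eigenvalues. Its eigenbundles $E_\lambda$ are holomorphic and mutually orthogonal, and $\theta_\infty$ maps $E_\lambda$ to $E_{\lambda+2}\otimes\Omega_X^1$.

For $p\in\Z$, let $E^p$ be the sum of the $E_\lambda$ with $\lfloor\lambda/2\rfloor=-p$. Then $E_\infty=\bigoplus_pE^p$ is a parallel orthogonal decomposition, and $\theta_\infty(E^p)\subset E^{p-1}\otimes\Omega^1_X$. The flat connection $\nabla_\infty+\theta_\infty+\theta_\infty^*$ therefore satisfies Griffiths transversality. It preserves the Hermitian form $\bigoplus_p(-1)^ph_\infty|_{E^p}$. This is a polarized complex variation of Hodge structure.
\qed

\section{Applications}\label{sec:app}

\subsection{Representations of finite energy}

We use the following known result; see \cite[\S\S2--3]{Cor} and \cite{Lab}. On a complete K\"ahler manifold, a semisimple representation of finite energy admits an equivariant harmonic map of finite energy, and this map is pluriharmonic. In other words, the representation is the monodromy of a harmonic bundle satisfying Condition \ref{cond} (A).

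\begin{cor}\label{cor:rep}
Let $X$ be a complete K\"ahler manifold, and let $\rho:\pi_1(X)\to GL(n,\C)$ be semisimple and of finite energy. There is a polarized complex variation of Hodge structure on $X$, with monodromy $\rho_0$, which has the following property. For every finitely generated group $\Gamma$ and every homomorphism $\iota:\Gamma\to\pi_1(X)$, the representations $\rho\circ\iota$ and $\rho_0\circ\iota$ lie in the same connected component of $\Hom(\Gamma,GL(n,\C))$.
\end{cor}
\pf
Apply Theorem \ref{thm:main} to the harmonic bundle of $\rho$. In a fixed basis of one fibre of $E$, the monodromies $\rho_t$ of $(E,t\theta,h_t)$, for $0<t\leq1$, form a continuous path with $\rho_1=\rho$. Suitable conjugates of $\rho_{t_i}$ converge to $\rho_0$. The connected components of $\Hom(\Gamma,GL(n,\C))$ are closed, and they are invariant under conjugation.
\qed

\begin{cor}\label{cor:SL}
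Let $X$ be a complete K\"ahler manifold of finite volume. Suppose that there is a smooth map with bounded differential from $X$ to a compact manifold $N$, possibly with boundary, which induces an isomorphism of fundamental groups.
\begin{itemize}
\item[(i)] Every connected component of $\Hom(\pi_1(X),GL(n,\C))$ contains the monodromy of a polarized complex variation of Hodge structure.
\item[(ii)] For $n\geq3$, the group $SL(n,\Z)$ is not a retract of $\pi_1(X)$.
\end{itemize}
\end{cor}
\pf
Every representation has finite energy, as we see by pulling back an equivariant map from the universal cover of $N$. Every connected component contains a semisimple representation. So (i) follows from Corollary \ref{cor:rep}.

For (ii) we follow Simpson's argument \cite{S92}. Suppose that $\pi_1(X)\to SL(n,\Z)$ has a section $\iota$. Let $\rho$ be the pull-back of the standard representation $\sigma$. The representation $\sigma$ is irreducible and locally rigid \cite{Mar}, so its conjugacy class is a connected component of $\Hom(SL(n,\Z),GL(n,\C))$. Hence $\rho_0\circ\iota$ is conjugate to $\sigma$, and $\sigma$ preserves a non-degenerate Hermitian form. As $\sigma$ is real, it is then isomorphic to its dual. This is false for $n\geq3$.
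\qed

\subsection{Tame and wild harmonic bundles}

\begin{cor}\label{cor:wild}
Let $\overline X$ be a compact K\"ahler manifold and $D$ a non-empty simple normal crossing divisor. Let $(E,\theta,h)$ be a tame, or a good wild, harmonic bundle on $X=\overline X\setminus D$. Then (i) and (ii) of Theorem \ref{thm:main} hold for $(E,\theta,h)$.
\end{cor}
\pf
Give $X$ a K\"ahler metric of Poincar\'e type. It is complete and has finite volume. By Mochizuki's acceptability theorem \cite{M07,M11}, which is local near $D$, the curvature $F(\nabla_h)$ is bounded with respect to this metric and $h$. So Condition \ref{cond} (B) holds.
\qed

When $\overline X$ is projective, every semisimple local system on $X$ carries a tame harmonic metric \cite{M07}. Corollary \ref{cor:wild} then gives a new proof of the deformation theorem of \cite{M06}.

\end{document}
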